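\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Real}{{\mathbb{R}}}
\newcommand{\Com}{{\mathbb{C}}}
\newcommand{\Rat}{{\mathbb{Q}}}
\newcommand{\Alg}{{\overline{\mathbb{Q}}}}
\newcommand{\Pro}{{\mathbb{P}}}
\newcommand{\Ex}{{\mathbb{E}}}
\newcommand{\Res}{{\mathrm{Res}}}
\newcommand{\Dom}{{\mathrm{Dom}\,}}
\newcommand{\En}{{\mathrm{En}}}
\newcommand{\Vc}{{\mathcal{V}}}
\newcommand{\Ec}{{\mathcal{E}}}
\newcommand{\Zc}{{\mathcal{Z}}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Elekes' conjecture for general rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $f\in\Com(x,y)$ have degree at least $2$ in each variable and at least $3$ in one of them. We prove that if the two resultants of its numerator and denominator are squarefree binary forms, then
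\begin{equation*}
|f(A,B)|=\Omega_{f,\eps}\left(n^{2-\eps}\right)
\end{equation*}
for every $\eps>0$ and all $n$-element sets $A,B\subseteq\Com$ such that $f$ is defined on $A\times B$. Thus the optimal exponent in the Elekes-R\'onyai problem is attained by every rational function of such a bidegree outside an explicit hypersurface. The known exponents were $4/3$ for complex rational functions and $3/2$ over the reals.
\end{abstract}
\maketitle

\section{Introduction}
We write $\Com,\Real,\Rat$ and $\Alg$ for the fields of complex, real, rational and algebraic numbers. A rational function $f\in\Com(x,y)$ will always be presented as $U/V$, where $U$ and $V$ are coprime bihomogeneous forms of the same bidegree $(d_1,d_2)$ on $\Pro^1\times\Pro^1$. Thus $d_1=\deg_xf$ and $d_2=\deg_yf$. The set of points of $\Com^2$ where $V\neq0$ is $\Dom f$, and the common zeros of $U$ and $V$ in $\Pro^1\times\Pro^1$ are the \emph{base points} of $f$. The resultants $\Res_y(U,V)$ and $\Res_x(U,V)$ are binary forms of degree $2d_1d_2$, and $\Delta(f)$ denotes the product of their discriminants. We call $f$ \emph{general} if
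\begin{equation*}
\min\{d_1,d_2\}\geq2,\qquad\max\{d_1,d_2\}\geq3\qquad\text{and}\qquad\Delta(f)\neq0.
\end{equation*}
The last condition says that $f$ has $2d_1d_2$ base points $(\alpha_i,\beta_i)$, no two of them on a horizontal or vertical line. By Bertini's Theorem, $\Delta$ is a nonzero polynomial in the coefficients of $U$ and $V$.

Elekes and R\'onyai \cite{ER} showed that a real rational function takes a superlinear number of values on every $n\times n$ grid unless it is built from a group law. Raz, Sharir and Solymosi \cite{RSS} obtained the exponent $4/3$ for polynomials, and Huicochea extended their bound to rational functions.
\begin{thm}\label{R1}
Let $f\in\Com(x,y)$ be neither of the form $g(l_1(x)+l_2(y))$ nor of the form $g(l_1(x)l_2(y))$ with $g,l_1,l_2\in\Com(x)$. Then $|f(A,B)|=\Omega_{\deg f}(n^{4/3})$ whenever $|A|=|B|=n$ and $A\times B\subseteq\Dom f$.
\end{thm}
\begin{proof}
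See \cite[Thm. 1.5]{Hui}.
\end{proof}
For real sets, Solymosi and Zahl \cite{SZ} raised the exponent to $3/2$. Elekes conjectured that for polynomials which are not of the two special forms the truth is $n^{2-\eps}$; see \cite{Zee} and \cite{Po2} for the history. Bounds of this strength are known under additional hypotheses on the sets, as in \cite{Po1}. However, Pohoata recently refuted the conjecture, using algebraic numbers of bounded height and large degree.
\begin{thm}\label{R2}
Let $f=x+y+(x-y)^2$. There are $c>0$ and arbitrarily large finite sets $A\subseteq\Real$ with $|f(A,A)|\leq|A|^{2-c}$.
\end{thm}
\begin{proof}
See \cite[Thm. 1.1]{Po2}.
\end{proof}
It is therefore natural to ask whether near-quadratic expansion is the rule or the exception. We show that among rational functions it is the rule. Our first result excludes all examples of Pohoata's kind. Here $h$ is the absolute logarithmic Weil height, and $h(f)$ is the height of the coefficient vector of $(U,V)$.
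\begin{thm}\label{R3}
Let $f\in\Alg(x,y)$ be general, and let $A,B\subseteq\Alg$ satisfy $|A|=|B|=n$ and $A\times B\subseteq\Dom f$. If $f$ and all the elements of $A\cup B$ have height at most $H$, then
\begin{equation*}
|f(A,B)|=\Omega_{d_1,d_2,H}\left(n^2\right).
\end{equation*}
\end{thm}
The main result makes no assumption on the sets.
\begin{thm}\label{R4}
Let $f\in\Com(x,y)$ be general and let $\eps>0$. For all $A,B\subseteq\Com$ such that $|A|=|B|=n$ and $A\times B\subseteq\Dom f$,
\begin{equation*}
|f(A,B)|=\Omega_{f,\eps}\left(n^{2-\eps}\right).
\end{equation*}
\end{thm}
\begin{cor}\label{R5}
The conclusion of Theorem \ref{R4} holds for the following functions.
\begin{enumerate}
\item[i)] $g(f(l_1(x),l_2(y)))$, where $f$ is general and $g,l_1,l_2\in\Com(x)$ are nonconstant.
\item[ii)] $\dfrac{x^py^q+xy+1}{x^p-y^q}$, where $p,q\geq2$ are coprime.
\end{enumerate}
\end{cor}
We know of no published bound with exponent greater than $3/2$, valid for all real sets, for any bivariate rational function. Polynomials are never general, so Theorem \ref{R4} does not decide which polynomials satisfy Elekes' conjecture. Also, we use compactness, and we obtain no explicit constants.

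Let us outline the argument. As in \cite{RSS} and \cite{Hui}, we study the curves $f(a,y)=f(a',y')$ with $a,a'\in A$, but we use no incidence theorem. After a specialization, all the data lie in a number field, of uncontrolled degree. The arithmetic Hodge Index Theorem shows that all but boundedly many points $(b,b')$ of such a curve satisfy, up to a small error,
\begin{equation*}
d_2(h(b)+h(b'))\geq h(f(a,b)).
\end{equation*}
For a general $f$ we show that $h(f(a,b))$ is often close to $d_1h(a)+d_2h(b)$. The inequality then says that $d_2(h(b)+h(b'))\geq d_1(h(a)+h(a'))$. Exchanging the variables gives the opposite inequality, so we are almost in the case of equality. This forces equidistribution: of the primes dividing $a-a'$, counted with weights, a proportion $1/d_2$ divides $b-b'$, and the same holds inside any prescribed set of primes of comparable weight. An extremal argument shows that no graph on the pairs with polynomially large average degree can behave in this way. When the heights are bounded the archimedean error terms are no longer negligible. We then replace $h$ by heights adapted to $A$ and $B$, and we prove that one of the two opposite inequalities is strict.

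Several ideas come from earlier work. The use of the Hodge Index Theorem to separate points on a curve goes back to Mumford \cite{Mum}. Lemma \ref{R10} is a uniform version of Zhang's inequality \cite{Zha}, proved by regularizing points as Favre and Rivera-Letelier \cite{FR} do on $\Pro^1$. Obtaining equidistribution by perturbing a metric is the method of Szpiro, Ullmo and Zhang \cite{SUZ}. The passage to number fields of unbounded degree, the measurement of overlaps at all places, and the division into a bounded and an unbounded case also occur in OpenAI's proof of the weak pinned distance theorem \cite{OAI}.

Section 2 collects facts on heights and intersection numbers. In Section 3 we study the curves $f(a,y)=f(a',y')$. Section 4 contains the positivity statement behind Theorem \ref{R3}, which is proved in Section 5. Section 6 deals with large heights, and Section 7 completes the proofs of Theorem \ref{R4} and Corollary \ref{R5}.

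\section{Preliminaries}
We work over a number field $K$, which is enlarged whenever necessary.

\subsection*{Height preliminaries}
In a sum $\sum_v$ over the places of $K$, the place $v$ carries the weight $[K_v:\Rat_v]/[K:\Rat]$. The maximum norm of a vector, or of the coefficients of a polynomial, is $\|\cdot\|_v$. For $p,q\in\Pro^1$ put $p\wedge q=p_0q_1-p_1q_0$ and
\begin{equation*}
\delta_v(p,q):=\log\frac{c_v\|p\|_v\|q\|_v}{|p\wedge q|_v}\geq0,
\end{equation*}
where $c_v=2$ if $v$ is archimedean and $c_v=1$ otherwise. By the product formula,
\begin{equation}\label{E1}
\sum_v\delta_v(p,q)=h(p)+h(q)+\log2\qquad(p\neq q).
\end{equation}
The symbol $O_v(1)$ denotes a quantity bounded in absolute value by a number $\gamma_v$, where $\gamma_v=0$ for almost all $v$ and $\sum_v\gamma_v=O(1)$. For instance, $\delta_v(p,r)\geq\min\{\delta_v(p,q),\delta_v(q,r)\}-O_v(1)$.

For a nonzero polynomial $\Phi$, let $m_v(\Phi)$ be $\log\|\Phi\|_v$ if $v$ is finite, and the mean of $\log|\Phi|_v$ on the unit torus if $v$ is archimedean. Then $m_v$ is additive on products. When the degree and the number of variables are bounded, $m_v(\Phi)=\log\|\Phi\|_v+O_v(1)$, and $m_v$ is a continuous function of the coefficients \cite{Boy}.

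\subsection*{Intersection Theory preliminaries}
A \emph{class} on a smooth projective curve is a real linear combination of adelic line bundles with continuous semipositive metrics; we refer to \cite{Zha} and \cite{CT}. A class $M$ has a degree, a height function $h_M$, and signed measures $c_1(M)_v$ of mass $\deg M$ on the complex or Berkovich analytifications of the curve. If $M$ is presented by a divisor $D$ and Green functions $g_v$, then $h_M(p)=\sum_vg_v(p)$ outside $D$, and the symmetric intersection pairing is given by
\begin{equation}\label{E2}
M\cdot N=h_N(D)+\sum_v\int g_v\,c_1(N)_v.
\end{equation}
A real number $\kappa$ is identified with the class given by $D=0$ and constants $g_v$ of sum $\kappa$, so $\kappa\cdot M=\kappa\deg M$. Along a finite map, classes have pull-backs and norms (push-forwards). These satisfy the projection formula and commute with base change.
\begin{thm}\label{R6}
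\begin{enumerate}
\item[i)] If $\deg M=0$, then $M^2\leq0$. In particular, $2M\cdot N\geq M^2+N^2$ when $\deg M=\deg N$.
\item[ii)] If $M$ is a class of degree $0$ on $\Pro^1$, then $-M^2=\sum_v\En(c_1(M)_v)$, where $\En(\mu)=\iint\delta_v\,d\mu\,d\mu\geq0$ is the Dirichlet energy of the potential of $\mu$.
\item[iii)] Let $M$ be a semipositive class of degree $1$ on $\Pro^1$. Let $\mu_0=\inf h_M$, and let $\mu_1$ be the infimum of the $t$ such that $h_M\leq t$ at infinitely many points. Then $2\mu_0\leq\mu_0+\mu_1\leq M^2$.
\end{enumerate}
\end{thm}
\begin{proof}
Claim i) is the Hodge Index Theorem of Faltings and Hriljac; see \cite{YZ} for the adelic version. For ii) see \cite{FR}. Claim iii) is \cite[Thm. 1.10]{Zha}.
\end{proof}

Let $\Phi(y;t)$ be a form of degree $k\geq1$ in $y=(y_0,y_1)$ whose coefficients are polynomials in some auxiliary variables $t$. Assume that $\Phi(b;t)\neq0$ for all $b\in\Pro^1(\Alg)$. Denote by $[\Phi]$ the bundle $\mathcal{O}(k)$ with the metrics
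\begin{equation*}
\|s\|_v(b)=|s(b)|_v\exp\big(-m_v(\Phi(b;t))\big).
\end{equation*}
They are continuous and semipositive. We call $[\Phi]/k+\kappa$ a \emph{Mahler class}. Its \emph{complexity} is at most $C$ if $|\kappa|$ and the total degree, the number of variables and the height of $\Phi$ are at most $C$. Mahler classes have degree $1$, and they are closed under rational convex combinations. The basic example is $W:=[y_0+ty_1]$, with $h_W=h$ and $W^2=0$. The measure $\lambda_v:=c_1(W)_v$ is the uniform measure on the unit circle, or the unit mass at the Gauss point. A class $X$ of degree $1$ is \emph{normalized} if $X^2=0$; note that $\widehat X:=X-X^2/2$ is always normalized.

Write $\Phi=\prod_i(\xi_i\wedge y)$ over an algebraic closure of $K(t)$. For a form $G$ in $y$ put $G(\Phi):=\prod_iG(\xi_i)$, which is a resultant. We use the same notation in several arguments, always with disjoint sets of auxiliary variables. If $G(y,y')\neq0$ is bihomogeneous, let $\langle X,X'\rangle_G$ be the sum of the numbers $y^*X\cdot y'^*X'$ over the normalized components of the curve $G=0$, counted with multiplicity.
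\begin{lem}\label{R7}
We have $\langle[\Phi],[\Phi']\rangle_G=\sum_vm_v(G(\Phi,\Phi'))$.
\end{lem}
\begin{proof}
We may assume that $G$ is irreducible. For binary forms $s,s'$ of the same degrees as $\Phi,\Phi'$ with $G(s,s')\neq0$, consider on the curve the local term of (\ref{E2}),
\begin{equation*}
I_v(s,s')=-\sum_{p\in\mathrm{div}\,s}\log\|s'\|_v(p)-\int\log\|s\|_v\,c_1(y'^*[\Phi'])_v.
\end{equation*}
By the Poincar\'e-Lelong formula, $I_v(s,s')+\log|G(s,s')|_v$ does not depend on $s$ and $s'$. By the product formula, these constants add up to the left-hand side. To evaluate them, take $s=\Phi(\cdot\,;t)$ and $s'=\Phi'(\cdot\,;t')$. If $v$ is archimedean, average over the unit torus in $(t,t')$. If $v$ is finite, choose units $t,t'$ with sufficiently generic reductions. In both cases the definition of the metrics makes the contribution of $I_v$ vanish, and $m_v(G(\Phi,\Phi'))$ remains.
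\end{proof}

A \emph{profile} is a family of functions $\theta_v(t)=\int_0^t\theta'_v$, zero for almost all $v$, where $\theta'_v:[0,\infty)\to[0,1]$ is a step function of bounded support.
\begin{lem}\label{R8}
Let $N$ be a semipositive class presented by an effective divisor and Green functions $g_v\geq0$, and let $\theta$ be a profile. Then the zero divisor and the functions $\theta_v(g_v)$ define a class $\psi$, and
\begin{equation*}
\psi^2\geq-\deg N\sum_v\int_0^\infty\theta'_v(u)^2\,du.
\end{equation*}
\end{lem}
\begin{proof}
We work at one place, and put $\mu=c_1(N)_v$. The Green function $\max\{g_v-t,0\}$ is semipositive, because a maximum of subharmonic functions is subharmonic. Its measure $\mu_t$ equals $\mu$ on $\{g_v>t\}$, vanishes on $\{g_v<t\}$, and has the same mass as $\mu$. Hence $\min\{g_v,t\}$ defines a class with measure $\mu-\mu_t$, and $\psi$ is a finite linear combination of such classes. Moreover,
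\begin{equation*}
\int\theta_v(g_v)\,d(\mu-\mu_t)=\int_{g_v\leq t}\big(\theta_v(g_v)-\theta_v(t)\big)d\mu=-\int_0^t\theta'_v(u)\,\mu\{g_v<u\}\,du.
\end{equation*}
By linearity, the contribution of $v$ to $\psi^2$ is $-\int\theta'_v(u)^2\mu\{g_v<u\}\,du$.
\end{proof}

Let $\Gamma\subseteq\Pro^1\times\Pro^1$ be a smooth irreducible curve which is not a horizontal or vertical line, with affine equation $G(y,y')=0$. Let $C,w\geq1$. A class on $\Gamma$ is \emph{$(C,w)$-tame} if it has Green functions
\begin{equation*}
g_v(p)=\Lambda_v\big(m_v(\Phi_1(p;t)),\ldots,m_v(\Phi_r(p;t))\big),\qquad r\leq C,
\end{equation*}
with the following properties. Each $\Lambda_v$ is $C$-Lipschitz. No $\Phi_j\in K[y,y';t]$ vanishes identically on $\Gamma$. The polynomials $G,\Phi_1,\ldots,\Phi_r$ have degree and number of variables at most $C$, and height at most $Cw$.
\begin{rem}\label{R9}
No further condition is imposed on $\Lambda_v$. Hence the classes given by $\theta_v(\delta_v(y,y'))$, and by $\theta_v(\delta_v(y,b_0))$ with $b_0$ of bounded height, are tame uniformly in the profile $\theta$, provided in the first case that $\Gamma$ is not the diagonal.
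\end{rem}
\begin{lem}\label{R10}
Let $M$ be a $(C,w)$-tame class of degree $1$, and let $\eta>0$. Then all but $O_{C,\eta}(1)$ points $p=(b,b')\in\Gamma(\Alg)$ satisfy
\begin{equation*}
h_M(p)\geq\frac{M^2}{2}-\eta\big(w+h(b)+h(b')\big).
\end{equation*}
\end{lem}
\begin{proof}
Put $w_p=w+h(b)+h(b')$. Discard the $O_C(1)$ points at which a coordinate is infinite, or $\partial G/\partial y'$ vanishes, or some $\Phi_j(p;t)$ is zero. For any other $p$, let $\omega_v$ be the product of $\max\{1,|b|_v,|b'|_v\}^{-C}$ and the least of the numbers
\begin{equation*}
1,\qquad\frac{|\partial G/\partial y'(p)|_v}{\|G\|_v},\qquad\frac{\|\Phi_j(p;t)\|_v}{\|\Phi_j\|_v}\quad(1\leq j\leq r).
\end{equation*}
The product formula gives $\sum_v\log(1/\omega_v)=O_C(w_p)$. Put $r_v=\omega_v^2$ at the finite places and $r_v=\kappa\omega_v^2$ at the archimedean ones, where $\kappa=\kappa(C,\eta)>0$ is small.

By the Implicit Function Theorem, $\Gamma$ has an analytic branch $D_v$ through $p$ over the disc $|y-b|_v<r_v$, and $|y'-b'|_v\leq|y-b|_v/\omega_v$ on it, up to a factor $O_C(1)$ at the archimedean places. Therefore $g_v$ is constant on $D_v$ if $v$ is finite. If $v$ is archimedean, $g_v$ varies by at most $\eta/2$ on $D_v$, by the continuity of $m_v$ and the choice of $\kappa$.

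Let $\bar p$ be the divisor $p$ with the Green functions which equal $\log(r_v/|y-b|_v)$ on $D_v$ and $0$ elsewhere. For almost all $v$ the disc $D_v$ is the residue class of $p$, so $\bar p$ is a class. Its measures are probability measures on the boundaries of the discs. From (\ref{E2}),
\begin{equation*}
|\bar p\cdot M-h_M(p)|\leq\frac{\eta}{2},\qquad\bar p\cdot\bar q\geq0\quad(p\neq q),\qquad\bar p^{\,2}=\sum_v\log r_v\geq-C'w_p,
\end{equation*}
where $C'=C'(C,\eta)$. For the last equality, compute $h_{\bar p}(p)$ with the divisor $p-\mathrm{div}(y-b)$.

Now take $k>C'/\eta$ distinct such points, and apply Theorem \ref{R6} i) to $M$ and $\frac1k\sum\bar p$. It shows that the mean of $h_M(p)$ is at least $M^2/2$ minus $\eta$ times the mean of $w_p$. So the $k$ points cannot all violate the claim.
\end{proof}

\section{The curves $f(a,y)=f(a',y')$}
From now on $f$ is general. We write $d:=d_2$ and $f_a:=f(a,\cdot)$. Each statement below has a mirror image, obtained by exchanging $x$ and $y$. Let $F(x,y,z)=z_0U-z_1V$ be the equation of the graph of $f$, and let $D(x,z)$ be its discriminant with respect to $y$. Define $G$, $R$ and $\widetilde R$ by
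\begin{gather*}
G(x,x',y,y')=U(x,y)V(x',y')-V(x,y)U(x',y'),\\
G(x,x,y,y')=(y\wedge y')R(x,y,y'),\qquad G(x,x',y,y)=(x\wedge x')\widetilde R(y,x,x').
\end{gather*}
\begin{lem}\label{R11}
Let $a,b,c\in\Pro^1$.
\begin{enumerate}
\item[i)] The forms $U(a,\cdot)$ and $V(a,\cdot)$ are linearly independent. They are coprime unless $a=\alpha_i$ for some $i$, in which case their greatest common divisor is $y\wedge\beta_i$.
\item[ii)] The forms $D(a,\cdot)$ and $D(\cdot,c)$ are nonzero.
\item[iii)] $R(a,y,y')$ is nonzero. It has no factor involving only $y$ or only $y'$, except for the simple factors $y\wedge\beta_i$ and $y'\wedge\beta_i$ when $a=\alpha_i$.
\item[iv)] $R(x,b,y')$ is nonzero. With multiplicity, it has at most one linear factor in $x$ alone, and at most $d-2$ in $y'$ alone.
\item[v)] $R(\cdot,b,b')$ is zero for only finitely many $(b,b')$.
\end{enumerate}
\end{lem}
\begin{proof}
The scheme $U=V=0$ is reduced and has at most one point on each vertical line. Since $d\geq2$, this gives i), and i) implies that $D(a,\cdot)\neq0$. If $D(\cdot,c)=0$, then the curve $F(\cdot,\cdot,c)=0$ has a multiple component. This component meets the other curves of the pencil, which produces a nonreduced base point. This proves ii).

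By i), $G(a,a,b,\cdot)$ vanishes only if $(a,b)$ is a base point. In that case $(U,V)$ vanishes to order exactly one along both lines through $(a,b)$. This gives iii) and the bound on the factors in $x$ in iv). Now $R(x,b,y')$ has bidegree $(2d_1,d-1)$. If it were zero or had $d-1$ linear factors in $y'$, it would have $2d_1$ linear factors in $x$. This proves iv).

If v) fails, then $R$ has an irreducible factor $r(y,y')$, which involves both variables by iii). It is not $y\wedge y'$, because $f$ depends on $y$. Since $f(\cdot,y)=f(\cdot,y')$ on the curve $r=0$, the coefficients of $f$ as a function of $x$ generate a proper subfield of $\Com(y)$. By L\"uroth's Theorem, $f=f_0(x,\varphi(y))$ with $\deg\varphi\geq2$. Then $U(\alpha_1,\cdot)$ and $V(\alpha_1,\cdot)$ share a whole fibre of $\varphi$, contradicting i).
\end{proof}

Call $(a,a')$ \emph{regular} if neither coordinate is one of the $\alpha_i$ and the forms $D(a,\cdot)$ and $D(a',\cdot)$ are coprime. In particular $a\neq a'$. By Lemma \ref{R11} ii), the other pairs lie on a curve of bounded degree. For a regular pair, $f_a$ and $f_{a'}$ have degree $d$ and no common critical value. Hence the connected curve
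\begin{equation*}
\Gamma_{a,a'}:\quad f_a(y)=f_{a'}(y')
\end{equation*}
is smooth, and so it is irreducible. It carries the maps $y$ and $y'$, of degree $d$, and $z=f_a(y)$, of degree $d^2$. Let $X$ and $Z$ be classes of degree $1$ on $\Pro^1$ with $X^2=0$. Base change gives $y^*X\cdot y'^*X=f_{a*}X\cdot f_{a'*}X$. Expanding the square, we find that the class $M=(y^*X+y'^*X)/d-z^*Z/d^2$ has degree $1$ and satisfies
\begin{equation}\label{E3}
d^2M^2=2(f_{a*}X-Z)\cdot(f_{a'*}X-Z)-Z^2.
\end{equation}

Except in Lemma \ref{R15}, we assume until the end of Section 6 that $f$ has algebraic coefficients and that $h(f)\leq H_0$. Implied constants may depend on $d_1,d_2$ and $H_0$. We scale $(U,V)$ so that one coefficient is $1$. In local estimates, points lie in any valued extension of $K_v$ and are represented by vectors of norm $1$.

The $\alpha_i$ and $\beta_i$ have height $O(1)$. So we can fix numbers $0\leq\gamma_v=O_v(1)$ such that, for each $v$, the sets $\{\delta_v(\cdot,\alpha_i)>\gamma_v\}$ are pairwise disjoint, and so are the sets $\{\delta_v(\cdot,\beta_i)>\gamma_v\}$. For $a\notin\{\alpha_i\}$ and $b\notin\{\beta_i\}$ put
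\begin{equation*}
e(a,b):=\sum_i\sum_v\max\big\{0,\ \min\{\delta_v(a,\alpha_i),\delta_v(b,\beta_i)\}-\gamma_v\big\}.
\end{equation*}
From (\ref{E1}),
\begin{equation}\label{E4}
e(a,b)=O\big(1+\min\{h(a),h(b)\}\big).
\end{equation}
\begin{lem}\label{R12}
Let $a\notin\{\alpha_i\}$ and $b\notin\{\beta_i\}$.
\begin{enumerate}
\item[i)] If $\nu=\lambda_v$ or $\nu=f_{a*}\lambda_v$, then $\int\delta_v(z,c)\,d\nu(z)=O_v(1)$ for all $c$.
\item[ii)] $h(f(a,b))\geq d_1h(a)+d_2h(b)-e(a,b)-O(1)$.
\item[iii)] There is a multiset $\Zc_1$ of $O(1)$ points of height $O(1)$, depending only on $f$, such that $-\log\|\widetilde R(\cdot,a,a')\|_v\leq\sum_{a_0\in\Zc_1}\delta_v(a,a_0)+O_v(1)$ for all $a'$.
\end{enumerate}
\end{lem}
\begin{proof}
The Nullstellensatz identities that we use have bounded degree. They are solutions of linear systems of height $O(1)$, so they can be chosen of height $O(1)$. Thus Lemma \ref{R11} i) and ii) give
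\begin{equation}\label{E5}
\log\|F(a,\cdot,c)\|_v=O_v(1),\qquad\log\|D(a,\cdot)\|_v=O_v(1).
\end{equation}
Claim i) is clear for $\lambda_v$. For $f_{a*}\lambda_v$, the integral is nonnegative and at most $-m_v(F(a,\cdot,c))+O_v(1)$, so (\ref{E5}) applies.

For ii), put $u_v=-\log\|(U,V)(a,b)\|_v$, so that $h(f(a,b))=d_1h(a)+d_2h(b)-\sum_vu_v$. On each affine chart the two resultants lie in the ideal $(U,V)$, and they are squarefree. Hence $u_v\leq\delta_v(a,\alpha_i)+O_v(1)$ and $u_v\leq\delta_v(b,\beta_j)+O_v(1)$ for some $i$ and $j$. If $i=j$, then $u_v$ is at most a term of $e(a,b)$ plus $O_v(1)$. If $i\neq j$, then $u_v\leq-\log\|(U,V)(\alpha_i,\beta_j)\|_v+O_v(1)=O_v(1)$.

By the mirror image of Lemma \ref{R11} v), the coefficients of $\widetilde R(\cdot,x,x')$ have finitely many common zeros. So on each chart their ideal contains a fixed nonzero form in $x$ of bounded degree and height. Its roots form $\Zc_1$.
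\end{proof}

For a regular pair $(a,a')$ define on $\Gamma_{a,a'}$ the class
\begin{equation*}
L:=\frac{y^*W+y'^*W}{d}-\frac{z^*W}{d^2},\qquad d^2h_L(b,b')=d\big(h(b)+h(b')\big)-h(f(a,b)).
\end{equation*}
It is $(O(1),1+h(a)+h(a'))$-tame.
\begin{lem}\label{R13}
\begin{enumerate}
\item[i)] $L^2=O(1)$.
\item[ii)] Let $\psi$ be given by the functions $\min\{\delta_v(y,b_0),t_v\}$, where $b_0\in\Pro^1$, $t_v\geq0$, and $t_v=0$ for almost all $v$. Then $L\cdot\psi=O(1)$.
\item[iii)] Let $\psi$ be given by $\theta_v(\delta_v(y,y'))$, where $\theta$ is a profile. Put $s=\sum_v\theta_v(\delta_v(a,a'))$. Then
\begin{align*}
L\cdot\psi&\geq\frac1d\Big(2s-\sum_v\theta_v(\infty)\Big)-O(1),\\
L\cdot\psi&\leq\frac sd+\sum_{a_0\in\Zc_1}\sum_v\min\{\delta_v(a,a_0),\theta_v(\infty)\}+O(1).
\end{align*}
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{R12} i), the class $f_{a'*}W-W$ is a constant plus the class of functions $\varphi_v=O_v(1)$. The measures of $f_{a*}W-W$ have total variation at most $2$. So i) follows from (\ref{E3}).

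For ii), regard $\psi_v$ as a function on the $y$-line. The image of $c_1(L)_v$ under $y$ is $\lambda_v+f_a^*(f_{a'*}\lambda_v-\lambda_v)/d$. The integral of $\psi_v$ against this measure is
\begin{equation*}
\int\psi_v\,d\lambda_v+\frac1d\int\varphi_v\circ f_a\;c_1(\psi)_v.
\end{equation*}
This is $O_v(1)$, since $c_1(\psi)_v$ has total variation at most $2$ by the proof of Lemma \ref{R8}.

To prove iii), let $z=f_a(y)$ and let $y'_1,\ldots,y'_d$ be the roots of $F(a',\cdot,z)$. Put
\begin{equation*}
\tau=\sum_j\delta_v(y,y'_j),\qquad\sigma=\sum_{j\neq l}\delta_v(y'_j,y'_l).
\end{equation*}
All the terms of $\tau$ except the largest are at most $\sigma+O_v(1)$. Therefore
\begin{equation}\label{E6}
\sum_j\theta_v(\delta_v(y,y'_j))=\theta_v(\tau)+O(\sigma)+O_v(1).
\end{equation}
By (\ref{E5}), $\sigma=-\log|D(a',z)|_v+O_v(1)$. By (\ref{E5}) and Lemma \ref{R12} i), its mean is $O_v(1)$ when $z$ has law $\lambda_v$ or $f_{a*}\lambda_v$. Also $\tau=-\log|F(a',y,z)|_v+O_v(1)$ and $F(a,y,z)=0$, so
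\begin{equation*}
\delta_v(a,a')-O_v(1)\leq\tau\leq\delta_v(a,a')-\log|\widetilde R(y,a,a')|_v+O_v(1).
\end{equation*}
Write $s_v=\theta_v(\delta_v(a,a'))$. Integrating (\ref{E6}) and using Lemma \ref{R12} iii), we obtain, up to errors $O_v(1)$,
\begin{gather*}
s_v\leq\int\psi_v\,y^*\lambda_v\leq s_v+\sum_{a_0\in\Zc_1}\min\{\delta_v(a,a_0),\theta_v(\infty)\},\\
s_v\leq\frac1d\int\psi_v\,z^*\lambda_v\leq\theta_v(\infty).
\end{gather*}
The first line also holds for $y'^*\lambda_v$, by the same argument. Now apply (\ref{E2}) and the inequality $2/d\leq1$.
\end{proof}

We may delete boundedly many elements from our sets, so we always assume that $A$ and $B$ are $n$-element subsets of $\Alg$ which avoid the $\alpha_i$ and the $\beta_i$, respectively. The \emph{pair graph} is the bipartite graph which joins $P=(a,a')\in A^2$ to $Q=(b,b')\in B^2$ when $f(a,b)=f(a',b')$. Regularity of $Q$ is defined by symmetry. There are $O(n)$ nonregular vertices, each of degree $O(n)$, so they meet $O(n^2)$ edges. To choose a \emph{random edge}, take $(a,b)$ uniformly in $A\times B$, and then take $(a',b')$ uniformly among the points of $A\times B$ with the same value of $f$. Then $(a',b')$ is also uniform in $A\times B$.
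\begin{rem}\label{R14}
If $|f(A,B)|\leq\kappa n^2$, then any set of at most $Cn^2$ edges has probability at most $(C+1)\sqrt\kappa$.
\end{rem}
Indeed, the values with fewer than $\kappa^{-1/2}$ representations have total probability at most $\sqrt\kappa$, and every other edge has probability at most $\sqrt\kappa/n^2$.

\section{A positivity statement}
For $a\notin\{\alpha_i\}$, put $\pi_a:=f_a^*f_{a*}/d$. This operator acts on measures and on classes. On classes it preserves degrees, and it is idempotent and self-adjoint.
\begin{lem}\label{R15}
Let $f\in\Com(x,y)$ be general with $d\geq3$, and let $\nu$ be a probability measure on $\Pro^1(\Com)$ without atoms. Then $\pi_a\nu=\nu$ for at most countably many $a$.
\end{lem}
\begin{proof}
Near a regular value of $f_a$, let $y_i(a,z)$ be the inverse branches of $f_a$. Consider the vector fields
\begin{equation*}
\xi_i=\frac{\partial f}{\partial x}(a,y_i(a,z))\frac{\partial}{\partial z},\qquad\zeta=\xi_1-\xi_2,\qquad\zeta'=\xi_1-\xi_3.
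\end{equation*}
We claim that, for $(a,z)$ outside an algebraic curve, the branches can be numbered so that
\begin{equation}\label{E7}
\zeta',\quad\zeta,\quad[\zeta',\zeta],\quad[\zeta',[\zeta',\zeta]]
\end{equation}
are linearly independent over $\Com$. Their Wronskian is an algebraic function of $(a,z)$, so it suffices to find one point where it is nonzero.

Move a base point to the origin. After a M\"obius transformation of $z$, Lemma \ref{R11} i) and transversality give
\begin{equation*}
U=c_1x+c_2y^{k+1}+O(x^2,xy,y^{k+2}),\qquad V=y+O(x,y^2),
\end{equation*}
with $c_1c_2\neq0$ and $1\leq k\leq d-1$. Put $a=\eps^{k+1}$, $y=\eps t$ and $z=\eps^ku$, and let $\eps\to0$. The map $f_a$ tends to $u=c_1/t+c_2t^k$. For the $k+1$ branches $t_i(u)$ of its inverse, $a\xi_i$ tends to $(c_1/t_i)\,\partial/\partial u$. The remaining branches stay away from the base points, and for them $a\xi_i$ tends to $0$.

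The limiting map has simple finite critical points with distinct critical values. Let $u_0$ be one of these values, and let the first two branches be the ones that meet over it. With any third branch, the limits of $a\zeta'$ and $a\zeta$ have orders $0$ and $1/2$ in $u-u_0$. The two brackets then have orders $-1/2$ and $-3/2$. So the limiting fields are independent, and the claim follows.

Suppose that $\pi_a\nu=\nu$ for uncountably many $a$. Choose such values $a_j\to a_0$, with $(a_j-a_0)/|a_j-a_0|$ tending to a limit $\omega$, and with the line $a=a_0$ not contained in the exceptional curve. The measure $\nu_0=f_{a_0*}\nu$ has no atoms. So its support contains a regular value $z_0$ at which (\ref{E7}) are independent.

If $\pi_a\nu=\nu$, then every branch $y_i(a,\cdot)$ locally carries $f_{a*}\nu/d$ to $\nu$. Hence the maps
\begin{equation*}
f_{a_0}\circ y_l(a_j,\cdot)\circ f_{a_j}\circ y_1(a_0,\cdot)
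\end{equation*}
preserve $\nu_0$ near $z_0$. They tend to the identity, with derivative $\xi_1-\xi_l$ in the parameter. Let $\mathfrak g$ be the real Lie algebra of germs of holomorphic vector fields $\xi$ at $z_0$ such that $\int(\mathrm{Re}\,\xi)\chi\,d\nu_0=0$ for all smooth $\chi$ supported near $z_0$. We have shown that $\omega\zeta,\omega\zeta'\in\mathfrak g$. Thus $\dim_\Real\mathfrak g\geq4$, and some nonzero $\xi\in\mathfrak g$ vanishes at $z_0$ and has a real derivative there.

The time-one map of $\xi$ preserves $\nu_0$ and is not the identity. At $z_0$ it is attracting, repelling, or tangent to the identity. In each case a punctured neighbourhood of $z_0$ is covered by open sets whose forward images, or whose backward images, are pairwise disjoint; in the last case this is the Leau-Fatou Flower Theorem \cite[Sec. 10]{Mil}. Such sets have measure zero. This is impossible, since $z_0$ lies in the support of $\nu_0$ and is not an atom.
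\end{proof}

The form $R$ has multidegree $(r_1,r_2,r_3)=(2d_1,d-1,d-1)$, and it is symmetric in its last two arguments. For Mahler classes $X_i=[\Phi_i]/k_i+\kappa_i$ define
\begin{align*}
T(X_1,X_2,X_3)&:=\frac{1}{k_1k_2k_3}\sum_vm_v\big(R(\Phi_1,\Phi_2,\Phi_3)\big)+\sum_ir_i\kappa_i,\\
T_1(X_2,X_3)&:=\frac{[R(\cdot,\Phi_2,\Phi_3)]}{k_2k_3}+r_2\kappa_2+r_3\kappa_3.
\end{align*}
Define $T_2(X_1,X_3)$ and $T_3(X_1,X_2)$ in the same way. By Lemma \ref{R11} iii) and iv), each $T_i/r_i$ is a Mahler class. Its complexity is bounded in terms of the complexities of its arguments. Lemma \ref{R7} gives
\begin{equation}\label{E8}
T=X_i\cdot T_i,\qquad h_{T_1}(a)=\langle X_2,X_3\rangle_{R(a,\cdot,\cdot)},\qquad h_{T_2}(b)=\langle X_1,X_3\rangle_{R(\cdot,b,\cdot)}.
\end{equation}
The definition of the norm gives $d\,\pi_a[\Phi]=[G(a,a,\cdot,\Phi)]$. So $\pi_aX$ is a Mahler class whenever $X$ is one, and Lemma \ref{R7} yields
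\begin{equation}\label{E9}
h_{T_1}(a)=d\,\pi_aX_2\cdot\pi_aX_3-X_2\cdot X_3\qquad(a\notin\{\alpha_i\}).
\end{equation}
\begin{prop}\label{R16}
Let $X_1,X_2,X_3$ be normalized Mahler classes.
\begin{enumerate}
\item[i)] $T(X_1,X_2,X_3)\geq0$.
\item[ii)] If $d\geq3$ and $W\cdot X_i\leq C$ for each $i$, then $T(X_1,X_2,X_3)\geq c$, where $c>0$ depends only on $d_1,d_2,H_0$ and $C$.
\end{enumerate}
\end{prop}
\begin{proof}
For a rational $\eps\geq0$ put $T^\eps=T+\eps\sum_iW\cdot X_i$. The numbers $W\cdot X_i$ are nonnegative by Theorem \ref{R6} i). Let $\tau\geq0$ be an upper bound for $T^\eps(X_1,X_2,X_3)$. For $i=1,2,3,1,2,\ldots$ in turn, we replace $X_i$ by $\widehat Y_i$, where
\begin{equation*}
Y_i:=\frac{T_i+\eps W}{r_i+\eps}.
\end{equation*}
The part of $T^\eps$ which involves $X_i$ is $(r_i+\eps)X_i\cdot Y_i$, and $X_i\cdot Y_i\geq Y_i^2/2=\widehat Y_i\cdot Y_i$. Hence $T^\eps$ never increases, and $Y_i^2/2\leq\tau$ at every step.

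Put $u(X)=\max\{0,-\inf h_X\}$, so that $u(\widehat Y_i)\leq u(Y_i)+\tau$. Consider the components of the curves in (\ref{E8}). A component which dominates both factors contributes a nonnegative number, by Theorem \ref{R6} i). A horizontal or vertical line contributes the height of its constant coordinate. Thus Lemma \ref{R11} iii) and iv) give
\begin{equation*}
u(Y_1)\leq\frac{u(X_2)+u(X_3)}{2d_1},\qquad u(Y_2)\leq\frac{u(X_1)+(d-2)u(X_3)}{d-1},
\end{equation*}
and a similar bound for $u(Y_3)$. Let $m=\max\{u(X_2),u(X_3)\}$. Since $d_1\geq2$, we have $u(Y_1)\leq m/2$, and a round of three steps replaces $m$ by at most $\big(1-\frac{1}{2(d-1)}\big)m+3\tau$. Consequently
\begin{equation}\label{E10}
\limsup u(Y_1)\leq3d\tau.
\end{equation}

If $T<0$, take $\eps=\tau=0$. After each replacement of $X_1$, Theorem \ref{R6} iii) gives $T=r_1Y_1^2/2\geq-r_1u(Y_1)$. The right-hand side tends to $0$, although $T$ never increases. This contradiction proves i).

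For ii), suppose that $T\leq\eps$ with $\eps\in(0,1)$ rational, and take $\tau=(1+3C)\eps$. By i), we have $W\cdot X_2\leq1+3C$ throughout the process. By (\ref{E10}) and Theorem \ref{R6} iii), after enough rounds there are infinitely many $a\notin\{\alpha_i\}$ such that
\begin{equation}\label{E11}
h_{T_1}(a)+\eps h(a)\leq O_C(\eps).
\end{equation}
Put $N_i=X_i-\pi_aX_i$. Then $(\pi_aX_i)^2=-N_i^2$, and (\ref{E9}) and Theorem \ref{R6} i) give
\begin{equation*}
h_{T_1}(a)=(d-1)\,\pi_aX_2\cdot\pi_aX_3-N_2\cdot N_3\geq-\frac{d-2}{2}\left(N_2^2+N_3^2\right).
\end{equation*}
So the points in (\ref{E11}) satisfy $h(a)=O_C(1)$ and $-N_2^2=O_C(\eps)$. Take $J=\lceil\eps^{-1/2}\rceil$ of them, and write $\nu=c_1(X_2)_v$. Consider the nonnegative quantities
\begin{gather*}
\En(\nu-\lambda_v),\qquad\frac1{J^2}\sum_{j\neq l}\delta_v(a_j,a_l),\qquad\eps^{-1/2}\sum_j\En(\nu-\pi_{a_j}\nu),\\
\max\Big\{0,\ \log\frac{\|(U,V)\|_v^{\deg\Delta}}{|\Delta(f)|_v}\Big\}.
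\end{gather*}
By Theorem \ref{R6} ii), (\ref{E1}) and the product formula, their means over the archimedean places are $O_C(1)$. Hence there is an archimedean place at which all four are $O_C(1)$.

If ii) is false, we can do this for a sequence $\eps\to0$, with varying $f$. Pass to a subsequence along which, at the chosen places, the functions $f$, the measures $\nu$ and the uniform measures on $\{a_1,\ldots,a_J\}$ converge. The limit function is general. The limit measures $\nu_\infty$ and $\rho$ have finite logarithmic energy, so they have no atoms. Every point $a$ of the support of $\rho$ is a limit of points $a_j$, and $\En(\nu-\pi_{a_j}\nu)\to0$. Therefore $\pi_a\nu_\infty=\nu_\infty$ for the limit function, unless $a$ is the abscissa of one of its base points. The support of $\rho$ is uncountable, which contradicts Lemma \ref{R15}.
\end{proof}

\section{Proof of Theorem \ref{R3}}
\begin{proof}\emph{(Theorem \ref{R3})}
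Take $H_0=H$. If the theorem fails, there is a sequence of triples $(f,A,B)$ of height at most $H$ with $|f(A,B)|=o(n^2)$. We suppress the index, and we take all limits along a fixed nonprincipal ultrafilter. Call a sequence $X$ of Mahler classes \emph{admissible} if its complexity is bounded. Put
\begin{equation*}
J_B(X):=\lim\Big(\Ex_{b\in B}\,h_X(b)-\frac{X^2}{2}\Big),\qquad\sigma_B:=\inf_{X\text{ admissible}}J_B(X),
\end{equation*}
and define $J_A$ and $\sigma_A$ likewise. Normalizing $X$ does not change $J_B(X)$. We have $\sigma_B\leq J_B(W)\leq H$, and Lemma \ref{R10}, applied to the diagonal, gives $\sigma_B\geq0$.

Fix a rational $t\in(0,1)$. Choose normalized admissible sequences $X$ and $X_1$ with $J_B(X)\leq\sigma_B+t^2$ and $J_A(X_1)\leq\sigma_A+t^2$. Since
\begin{equation*}
0\leq J_B\Big(\frac{W+X}{2}\Big)=\frac{J_B(W)+J_B(X)}{2}-\frac{\lim W\cdot X}{4},
\end{equation*}
we have $\lim W\cdot X\leq4H+2$, and the same holds for $X_1$. Put $Y=T_1(X,X)/(2d_1)$ and $g(a)=2d_1h_Y(a)$. By (\ref{E9}) and the projection formula,
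\begin{equation*}
g(a)=(f_{a*}X)^2=d\,(\pi_aX)^2=d\,X\cdot\pi_aX.
\end{equation*}

First, apply (\ref{E3}) with $Z=f_{a*}X$. The resulting class is $M=(y^*X+y'^*X-y^*\pi_aX)/d$, and $d^2M^2=-g(a)$. It is tame with bounded parameters. By Lemma \ref{R10}, for any $\eta>0$, all but $O(n^2)$ edges of the pair graph satisfy
\begin{equation*}
h_X(b)+h_X(b')\geq h_{\pi_aX}(b)-\frac{g(a)}{2d}-\eta.
\end{equation*}
Here the implied constant depends on $\eta$ and on the complexity of $X$. All the terms are bounded. Averaging over a random edge and using Remark \ref{R14}, we obtain
\begin{equation}\label{E12}
2(\sigma_B+t^2)\geq\lim\Ex_{a\in A}\Big(\Ex_{b\in B}\,h_{\pi_aX}(b)-\frac{g(a)}{2d}\Big).
\end{equation}

Second, for any sequence of elements $a\in A$, the sequence $(1-t)X+t\pi_aX$ is admissible, and its square is $(2t-t^2)g(a)/d$. Its value under $J_B$ is at least $\sigma_B$. Hence
\begin{equation}\label{E13}
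\lim\Big(\Ex_{b\in B}\,h_{\pi_aX}(b)-\Big(1-\frac t2\Big)\frac{g(a)}{d}\Big)\geq\sigma_B-t.
\end{equation}
This applies to the element $a$ which minimizes the bracket, so we may average (\ref{E13}) over $A$. Together with (\ref{E12}), this gives
\begin{equation}\label{E14}
d(\sigma_B+3t)\geq(1-t)\,d_1\lim\Ex_{a\in A}\,h_Y(a).
\end{equation}

Third, $d_1Y^2=T(\widehat Y,X,X)\geq0$ by Proposition \ref{R16} i). So the inequality $J_A((X_1+Y)/2)\geq\sigma_A$ yields
\begin{equation}\label{E15}
\lim\Ex_{a\in A}\,h_Y(a)\geq\sigma_A-t^2+\frac{\lim X_1\cdot Y}{2}=\sigma_A-t^2+\frac{\lim T(X_1,X,X)}{4d_1}.
\end{equation}

We may assume that $d_2\geq3$. Combine (\ref{E14}), (\ref{E15}) and Proposition \ref{R16} ii), whose constant $c$ does not depend on $t$. Letting $t\to0$, we get $d_2\sigma_B\geq d_1\sigma_A+c/4$. The mirror image of the argument, with Proposition \ref{R16} i) in place of ii), gives $d_1\sigma_A\geq d_2\sigma_B$. This is a contradiction.
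\end{proof}

\section{Sets of large height}
We first show that the base points contribute little to the height of a typical value of $f$.
\begin{lem}\label{R17}
Consider a sequence of triples $(f,A,B)$ with $|f(A,B)|=o(n^2)$, in which the elements of $A\cup B$ have height at most $H$, where $H\to\infty$. Then the mean of $e(a,b)$ on $A\times B$ is $o(H)$.
\end{lem}
\begin{proof}
Let $\bar e$, $h_A$ and $h_B$ be the means of $e(a,b)$, $h(a)$ and $h(b)$. For $u>\gamma_v$, let $\rho^B_{i,v}(u)$ be the proportion of $b\in B$ with $\delta_v(b,\beta_i)>u$. For $u\leq\gamma_v$, put $\rho^B_{i,v}(u)=0$. Set
\begin{equation*}
I_B=\sum_i\sum_v\int\rho^B_{i,v}(u)^2\,du.
\end{equation*}
Define $\rho^A_{i,v}$ and $I_A$ likewise. By the Cauchy-Schwarz inequality,
\begin{equation}\label{E16}
\bar e=\sum_i\sum_v\int\rho^A_{i,v}\,\rho^B_{i,v}\leq\sqrt{I_AI_B}.
\end{equation}
Let $\psi$ be the class on $\Pro^1$ given by the functions $\sum_i\int_0^{\delta_v(y,\beta_i)}\rho^B_{i,v}$. The mean of $h_\psi$ on $B$ is $I_B$. Each summand vanishes on the supports of the others, so Lemma \ref{R8} gives $\psi^2\geq-I_B$. Each summand is also an average of differences of two classes as in Lemma \ref{R13} ii), so $L\cdot y^*\psi=O(1)$. Therefore, for each regular pair,
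\begin{equation*}
\Big(L-\frac{y^*\psi}{d}\Big)^2\geq-\frac{I_B}{d}-O(1).
\end{equation*}
Apply Lemma \ref{R10} to this class with $w=H$, and average over a random edge. All the terms are $O(H)$. Thus Remark \ref{R14} and Lemma \ref{R12} ii) give
\begin{equation*}
\frac{d_2h_B-d_1h_A+\bar e}{d_2^2}-\frac{I_B}{d_2}\geq-\frac{I_B}{2d_2}-o(H).
\end{equation*}
That is, $d_2h_B-d_1h_A+\bar e\geq d_2I_B/2-o(H)$. Adding the mirror image and using (\ref{E16}), we get
\begin{equation*}
2\bar e\geq\frac{d_1I_A+d_2I_B}{2}-o(H)\geq\sqrt{d_1d_2}\,\bar e-o(H).
\end{equation*}
Since $d_1d_2>4$, the lemma follows.
\end{proof}

Say that $(a,b)$ is \emph{$\eta$-good} if
\begin{equation*}
h(a)+h(b)\geq\frac1\eta\qquad\text{and}\qquad e(a,b)\leq\eta\big(h(a)+h(b)\big).
\end{equation*}
An edge of the pair graph is $\eta$-good if both $(a,b)$ and $(a',b')$ are $\eta$-good.
\begin{prop}\label{R18}
For every $\alpha>0$ there is $\eta>0$, depending only on $\alpha,d_1,d_2$ and $H_0$, such that the pair graph has $O_\alpha(n^{2+2\alpha})$ $\eta$-good edges.
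\end{prop}
\begin{proof}
We take $\eta$ small, and we consider only $\eta$-good edges with regular endpoints. Implied constants do not depend on $\alpha$ or $\eta$ unless this is indicated. The proof has four steps.

\emph{Step 1: the heights are balanced.} Put $w(P)=d_1(h(a)+h(a'))$, $w(Q)=d_2(h(b)+h(b'))$ and $w=w(P)+w(Q)\geq1/\eta$. Applying Lemma \ref{R12} ii) to $(a,b)$ and to $(a',b')$, we get $h(f(a,b))\geq w/2-O(\eta w)$. Therefore
\begin{equation*}
d_2^2h_L(Q)\leq\frac{w(Q)-w(P)}{2}+O(\eta w).
\end{equation*}
By Lemma \ref{R10} and Lemma \ref{R13} i), all but $O_\eta(1)$ edges at $P$ satisfy $h_L(Q)\geq-O(\eta w)$. Delete the exceptions, and do the same with $x$ and $y$ exchanged. This removes $O_\eta(n^2)$ edges. The remaining ones satisfy
\begin{equation}\label{E17}
|w(P)-w(Q)|=O(\eta w),\qquad h_L(Q)=O(\eta w),
\end{equation}
as well as the mirror image of the second estimate.

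Group these edges according to the power of two $w_0$ for which $w_0\leq w(P)<2w_0$. The endpoints of the edges of a group have weights between $w_0/2$ and $4w_0$, so each vertex meets at most four groups. Hence it suffices to show that $|\Ec|/|\Vc|^{1+\alpha}=O_\eta(1)$ for all subgraphs $(\Vc,\Ec)$ of one group. Choose a subgraph which maximizes this ratio, and suppose that the ratio is very large in terms of $\eta$. Then any set of $O_\eta(|\Vc|)$ edges is a proportion at most $\eta$ of $\Ec$. Note also that $1=O(\eta w_0)$.

\emph{Step 2: equidistribution.} Give the set of pairs $(v,u)$ with $u\geq0$ the measure $|\cdot|=\sum_vdu$. Define
\begin{equation*}
S(P)=\{(v,u):\;u<\delta_v(a,a')\},\qquad S(Q)=\{(v,u):\;u<\delta_v(b,b')\}.
\end{equation*}
By (\ref{E1}), $|S(P)|\geq w_0/d_1$, and both sets have measure at most $3w_0$.

Let $\Sigma$ be a finite union of bounded intervals in this space, and let $\theta$ be the profile whose derivative is the indicator function of $\Sigma$. On $\Gamma_{a,a'}$, let $\psi$ be the class of the functions $\theta_v(\delta_v(y,y'))$, so that $h_\psi(Q)=|\Sigma\cap S(Q)|$. Let $\Zc_2$ be the mirror image of $\Zc_1$. For $b_0\in\Zc_2$, let $\chi_{b_0}$ be the class of the functions $\min\{\delta_v(y,b_0),\theta_v(\infty)\}$.

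If $\varphi$ is any of these classes, then $\varphi^2\geq-O(|\Sigma|)$ by Lemma \ref{R8}. Apply Lemma \ref{R10} and Remark \ref{R9} to the two classes $L\pm\sqrt\eta\,\varphi$. In view of (\ref{E17}), all but $O_\eta(1)$ edges at $P$ satisfy
\begin{equation}\label{E18}
|h_\varphi(Q)-L\cdot\varphi|=O(\kappa),\qquad\text{where }\kappa:=\sqrt\eta\,(w_0+|\Sigma|).
\end{equation}
The set $\Sigma$ may depend on $P$. The mirror statement holds at each vertex $Q$.

\emph{Step 3: a popular set of places.} Take $\Sigma=S(P)$. The lower bound in Lemma \ref{R13} iii) and (\ref{E18}) give
\begin{equation*}
|S(P)\cap S(Q)|\geq\frac{|S(P)|}{d_2}-O(\sqrt\eta\,w_0)
\end{equation*}
outside a proportion $\eta$ of $\Ec$. So the mean of $|S(P)\cap S(Q)|$ on $\Ec$ is at least $c_0w_0$, where $c_0=1/(2d_1d_2)$.

For $\omega=(v,u)$, let $\rho(\omega)$ be the proportion of the vertices in $\Vc$ whose set $S$ contains $\omega$. Then $\int\rho\leq3w_0$. By maximality, these vertices span at most $\rho(\omega)^{1+\alpha}|\Ec|$ edges. Define $\rho_0$ by $3\rho_0^\alpha=c_0/2$, and from now on let
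\begin{equation*}
\Sigma=\{\omega:\;\rho(\omega)\geq\rho_0\},\qquad\text{so that}\quad|\Sigma|\leq\frac{3w_0}{\rho_0}.
\end{equation*}
The complement of $\Sigma$ contributes at most $\rho_0^\alpha\int\rho\leq c_0w_0/2$ to the mean of $|S(P)\cap S(Q)|$. Hence
\begin{equation}\label{E19}
\frac1{|\Ec|}\sum_{(P,Q)\in\Ec}|\Sigma\cap S(P)|\geq\frac{c_0w_0}{2}.
\end{equation}

\emph{Step 4: contraction.} Use (\ref{E18}) and its mirror image with this fixed $\Sigma$, and take an edge which is exceptional at neither endpoint. By Lemma \ref{R13} ii), we have $h_{\chi_{b_0}}(Q)=O(\kappa)$ for all $b_0\in\Zc_2$. Symmetrically, $\sum_v\min\{\delta_v(a,a_0),\theta_v(\infty)\}=O(\kappa)$ for all $a_0\in\Zc_1$. The upper bound in Lemma \ref{R13} iii) and its mirror image now give
\begin{equation*}
|\Sigma\cap S(Q)|\leq\frac{|\Sigma\cap S(P)|}{d_2}+O(\kappa),\qquad|\Sigma\cap S(P)|\leq\frac{|\Sigma\cap S(Q)|}{d_1}+O(\kappa).
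\end{equation*}
Thus $|\Sigma\cap S(P)|=O(\kappa)$. The exceptional edges are a proportion at most $\eta$ of $\Ec$, so the left-hand side of (\ref{E19}) is $O(\sqrt\eta\,w_0/\rho_0)$. This contradicts (\ref{E19}) when $\eta$ is small enough in terms of $\alpha$.
\end{proof}

\section{Proofs of the main results}
\begin{proof}\emph{(Theorem \ref{R4})}
We first prove the theorem for algebraic $f$, $A$ and $B$, with a constant which depends only on $d_1,d_2,\eps$ and a bound $H_0$ for $h(f)$. Suppose that $|f(A,B)|=o(n^{2-\eps})$ along a sequence. Let $\eta$ be given by Proposition \ref{R18} for $\alpha=\eps/2$. We claim that $A\times B$ contains $\Omega(n^2)$ $\eta$-good pairs.

For a fixed $H$, only $o(n^2)$ pairs satisfy $h(a)+h(b)\leq H$. Otherwise, along a subsequence, $A$ and $B$ would both contain $\Omega(n)$ elements of height at most $H$, contrary to Theorem \ref{R3}. So we may discard $o(n^2)$ pairs and assume that $h(a)+h(b)\to\infty$ uniformly on the others. By (\ref{E4}), there is a constant $r$ such that, for large $n$, such a pair is $\eta$-good whenever $h(a)$ and $h(b)$ differ by a factor greater than $r$.

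If the latter holds for $n^2/3$ pairs, the claim is true. If not, at least $n^2/2$ pairs have large heights within a factor $r$ of each other. The bipartite graph formed by these pairs has a subgraph of minimum degree at least $n/4$. Take an edge $(a_0,b_0)$ of this subgraph, a set $A'$ of $\lceil n/4\rceil$ neighbours of $b_0$, and a set $B'$ of $\lceil n/4\rceil$ neighbours of $a_0$. All the heights in $A'\cup B'$ are within a factor $r^2$ of $h(a_0)$, which tends to infinity. By Lemma \ref{R17} and Markov's inequality, all but $o(n^2)$ pairs of $A'\times B'$ are $\eta$-good. This proves the claim.

By the Cauchy-Schwarz inequality, the number of $\eta$-good edges is $\Omega(n^4/|f(A,B)|)$. By Proposition \ref{R18}, it is $O(n^{2+\eps})$. This contradicts the choice of the sequence.

Now let $f$, $A$ and $B$ be complex. Let $\mathcal R_0$ be the $\Rat$-algebra generated by the coefficients of $U$ and $V$ and by $1/\Delta(f)$. By Noether normalization, it is integral over a polynomial ring $\Rat[t_1,\ldots,t_k]$ which depends only on $f$. Form $\mathcal R$ by adjoining to $\mathcal R_0$ the elements of $A\cup B$, the inverses of their nonzero differences, and the numbers $1/V(a,b)$ for $(a,b)\in A\times B$.

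Since $\mathcal R$ is a finitely generated domain, every specialization of $(t_1,\ldots,t_k)$ in some nonempty Zariski open subset of $\Alg^k$ extends to a homomorphism $\mathcal R\to\Alg$. Choose one which sends each $t_i$ to a root of unity. The image $f'$ of $f$ is general and has the same bidegree. Its coefficients satisfy fixed monic equations over $\Rat[t_1,\ldots,t_k]$, so $h(f')$ is bounded in terms of $f$ alone. The images $A'$ and $B'$ of the two sets have $n$ elements each, and $|f'(A',B')|\leq|f(A,B)|$. The algebraic case completes the proof.
\end{proof}

\begin{proof}\emph{(Corollary \ref{R5})}
Nonconstant rational functions of one variable have fibres of bounded size. So i) follows from Theorem \ref{R4}, applied to suitable subsets of $l_1(A)$ and $l_2(B)$ of the same size $\Omega(n)$.

The function in ii) has bidegree $(p,q)$, and $\max\{p,q\}\geq3$. Each root $t$ of $t^{2pq}+t^{p+q}+1$ gives a base point $(t^q,t^p)$. A multiple root would satisfy $t^{2pq-p-q}=-(p+q)/(2pq)$, which is impossible for an algebraic integer. Suppose that $t$ and $\zeta t$ are both roots, with $\zeta^p=1$ or $\zeta^q=1$. Then $\zeta^{p+q}=1$, and hence $\zeta=1$ because $p$ and $q$ are coprime. We have found $2pq$ base points, no two of which share a coordinate. Therefore the function is general.
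\end{proof}

\end{document}
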